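\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}
\def\C{{\mathbb C}}\def\F{{\mathbb F}}\def\P{{\mathbb P}}
\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\Orb{{\rm Orb}}\def\irr{{\rm irr}}
\def\O{{\mathcal O}}\def\V{{\mathcal V}}\def\QQ{{\mathcal Q}}
\def\c{{\mathfrak c}}\def\g{{\mathfrak g}}\def\one{{\mathbf 1}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\vspace{2ex}}

\title{The average size of the $4$-Selmer groups of elliptic curves is 7,\\
with a power-saving error term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Write each elliptic curve over $\Q$ as $E_{A,B}:y^2=x^3+Ax+B$, with
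$A,B\in\Z$ and no prime $p$ satisfying both $p^4\mid A$ and $p^6\mid B$.
Its height is $H(E_{A,B})=\max\{4|A|^3,27B^2\}$. The number of curves of
height less than $X$ has order $X^{5/6}$.

Bhargava and Shankar \cite{BS} proved that the $4$-Selmer group $S_4(E)$
has average size $7$, that is, $\sum_{H(E)<X}(\#S_4(E)-7)=o(X^{5/6})$.
Bhargava, Shankar, and Wang \cite{BSW} extended this to global fields.
For the $2$-Selmer group, Shankar and Taniguchi \cite{ST} obtained an
expansion with a secondary term $CX^{3/4}$. To our knowledge, no power
saving has been proved for the $4$-Selmer group. We prove the following.

\begin{theorem}\label{sharp}
For every $\epsilon>0$, we have
$$\sum_{H(E)<X}\bigl(\#S_4(E)-7\bigr)=O_\epsilon\bigl(X^{3/4+1/204+\epsilon}\bigr).$$
\end{theorem}

The term $1/204$ is caused only by the discontinuity of the cutoff, and
one integration removes it.

\begin{theorem}\label{cesaro}
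For every $\epsilon>0$, we have
$$\sum_{H(E)<X}\Bigl(1-\frac{H(E)}X\Bigr)\bigl(\#S_4(E)-7\bigr)
=O_\epsilon\bigl(X^{3/4+\epsilon}\bigr).$$
\end{theorem}

Both results hold in congruence families.

\begin{theorem}\label{cong}
Let $F$ be a family of elliptic curves $E_{A,B}$ defined by finitely many
congruence conditions on $A$ and $B$. Then Theorems $\ref{sharp}$ and
$\ref{cesaro}$ hold with the sums restricted to $F$, the implied constants
depending on $F$.
\end{theorem}

Taking differences in the first estimate, and a Mellin transform in the
second, gives:

\begin{corollary}
If $\vartheta>47/51$, then the average size of $S_4(E)$ over the curves
with $X\le H(E)<X+X^\vartheta$ tends to $7$. The series
$\sum_E(\#S_4(E)-7)H(E)^{-s}$ continues holomorphically to
${\rm Re}(s)>3/4$.
\end{corollary}

The exponent $3/4$ is that of the secondary term in \cite{ST}, and we
expect that it cannot be lowered. We do not prove this: we obtain no
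secondary term, and we have not been able to remove the $1/204$ from
Theorem~\ref{sharp}. Both theorems do go below $X^{19/24}$, the size of
the errors that the lattice point count, the cusp estimate, and the
geometric sieve each produce in \cite{BS}.

As in \cite{BS}, we count orbits of pairs of integral quaternary quadratic
forms. The twenty coefficients have size $T=X^{1/24}$, and we must save a
factor of $T^2$. There are three main steps.

The first concerns the local weights. In \cite{BS}, each integral orbit is
weighted by the reciprocal of the number of integral models of its
rational class. This weight is not periodic; in \cite{ST}, its analogue is
approximated by periodic functions. We replace it by a signed weight that
is defined modulo $p^2$ and sums to $1$ over the minimal models of each
soluble class. The construction rests on Sadek's description of these
models \cite{Sa1,Sa2}, and is in the spirit of Kottwitz's
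Euler--Poincar\'e functions \cite{Ko}.

For large $p$, the new weight differs from $1$ only on two subvarieties of
codimension $2$. On one, the pencil contains a form of rank at most $2$.
On the other, the two quadrics share a line. The geometric sieve of
Ekedahl and Bhargava \cite{Ek,Bh} saves only $T$ in codimension $2$. Our
second step is a sieve that saves $T^2$ on the first subvariety, by
eliminating two variables at once.

The third step treats lines modulo $m$. For $m>T^2$, we use the group law
on $S_4(E)$ to pass to the first subvariety. For $m\le T^2$, we count
directly. A line modulo $m$ leads to a second integral model, and the
symmetry between the two models controls the cusp.

Section 2 constructs the local weights. Section 3 develops the sieve.
Section 4 carries out the count and proves Theorem~\ref{cong}, which
contains Theorems \ref{sharp} and \ref{cesaro}.

\section{Local weights on pairs of quaternary quadratic forms}

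Let $U_R$ be the module of quadratic forms in $x_1,\ldots,x_4$ over a ring
$R$, and let $V_R=R^2\otimes U_R$. An element $v=(Q_1,Q_2)$ has
coefficients $a_{ij},b_{ij}$ and cuts out a scheme $C_v\subset\P^3_R$. Its
{\it member} at $\theta=(r:s)$ is $rQ_1+sQ_2$. The group
$$G_R=\{(g_2,g_4)\in\GL_2(R)\times\GL_4(R):\det g_2\det g_4=1\}/
\{(\lambda^{-2},\lambda)\}$$
acts on $V_R$. The invariants $I,J$ of the binary quartic form
$f_v=16\det(xQ_1+yQ_2)$ have degrees $8,12$ in $v$. Put
$\Delta=(4I^3-J^2)/27$ and $H=\max\{|I|^3,J^2/4\}$. We call $v\in V_\Q$
{\it irreducible} if $\Delta(v)\neq0$ and $f_v$ has no rational linear
factor. We call $v$ {\it soluble} over a field if $C_v$ has a point there.

\begin{proposition}[{\cite[\S2]{BS}}]\label{param}
Let $E$ be the elliptic curve $y^2=x^3-\frac I3x-\frac J{27}$ over $\Q$.
Then $S_4(E)$ is in bijection with the set of everywhere locally soluble
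$G_\Q$-orbits with invariants $(I,J)$. The stabilizers are isomorphic to
$E(\Q)[4]$. The irreducible orbits correspond to the elements with nonzero
image in $S_2(E)$.
\end{proposition}

In the notation of \cite{CFS}, we have $(I,J)=(c_4,2c_6)$. The {\it
minimal invariants} of $E$ are the values $(c_4,2c_6)$ of a minimal
Weierstrass equation. We say that $v$ has {\it level} $\ell$ at $p$ if its
invariants are obtained from the minimal ones by scaling by $(u^4,u^6)$
with ${\rm ord}_p(u)=\ell$.

We use the following consequences of Segre's classification of pencils of
quadrics \cite[Ch.~XIII]{HP}, valid in characteristic zero and in large
characteristic.
\begin{itemize}
\item The locus $Y\subset V$ where $C_v$ is not a geometrically integral
curve has codimension $2$.
\item Off a closed subset $Y_3\subset Y$ of codimension $3$ in $V$, a
point of $Y$ defines a curve with two nodes. This curve is either a cubic
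and a line, and then no member has rank $\le2$, or two conics, and then
exactly one member has rank $\le2$.
\item The set $Y_3$ consists of the triangles and the two-component
tacnodal curves (codimension $3$), the quadrilaterals and the unions of a
conic and two lines through a point (codimension $4$), and a closed set
$Y_5$ of codimension $5$. We have $v\notin Y_5$ exactly when $C_v$ is a
reduced curve with planar singularities.
\end{itemize}
The forms of rank $\le2$ have codimension $3$ in $U$. So the locus
$Y_6\subset Y_5$ where every member has rank $\le2$ has codimension at
least $6$. Off $Y_6$, at most three members have rank $\le 2$.

Throughout, $\eta\in(0,2)$ is fixed, $p_0$ is a large constant depending
on $\eta$ and $F$, and $\epsilon>0$ is arbitrarily small and may change
from line to line.

\subsection{A weight defined modulo $p^2$}

Let $v\in V_{\Q_p}$ have $\Delta(v)\ne0$. A {\it model} of $v$ is a coset
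$G_{\Z_p}g\subset G_{\Q_p}$ with $gv\in V_{\Z_p}$. Its {\it fibre} is the
geometric special fibre of $C_{gv}$. For a $G_{\Z_p}$-invariant function
$\psi$ on $V_{\Z_p}$, let $\Orb_v(\psi)$ be the sum of $\psi(gv)$ over the
models of $v$.

If $v$ is soluble, identify $C_v$ with its Jacobian $E$ and write the
hyperplane class as $3O+P$. Let $\mathcal E$ be the minimal regular model
of $E$, let $\Phi$ be the group of $\F_p$-rational components of the
N\'eron model, and let $s\in\Phi$ be the component of $P$.

\begin{proposition}\label{models}
Let $v$ be soluble of level $\ell\ge0$.
\begin{itemize}
\item[{\rm(a)}] A model whose fibre is a reduced curve has at worst
rational double points if and only if $\ell=0$.
\item[{\rm(b)}] Suppose $\ell=0$. The models whose fibre is a reduced
curve with every component defined over $\F_p$ are in bijection with the
multisets of four elements of $\Phi$ having sum $s$. The model is obtained
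from $\mathcal E$ by contracting the components outside the multiset, and
the multiplicities are the degrees of the remaining components.
\item[{\rm(c)}] The number of models whose fibre is a reduced curve is
$O((1+{\rm ord}_p\Delta)^4p^{4\ell})$.
\end{itemize}
\end{proposition}

\begin{proof}
Such a model is normal and has trivial dualizing sheaf. It therefore has
at worst rational double points exactly when its minimal
desingularization is $\mathcal E$. By \cite[\S4]{Sa1}, this is equivalent
to $\ell=0$. Part (b) is the case of reduced fibres in \cite[\S4]{Sa2}.

For (c), note that a model is determined by the components of its fibre,
viewed as valuations, together with their degrees. Each component has
multiplicity one, so it arises from $\mathcal E$ by successively blowing
up smooth points of the special fibre. Each blow-up raises the order of
vanishing of the N\'eron differential by one, so there are exactly $\ell$
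of them. Hence $O((1+{\rm ord}_p\Delta)p^{k\ell})$ such valuations are
defined over $\F_{p^k}$. Now count Frobenius-stable multisets of size
four.
\end{proof}

We define $w_p$ on $V_{\Z_p}$, for every prime $p$. It is zero unless the
fibre is a reduced curve with every component defined over $\F_p$, in
which case it is as follows.
\begin{center}
\begin{tabular}{|l|c|}\hline
Fibre & $w_p$\\\hline\hline
integral curve & $1$\\
cubic and line & $1/2$\\
two conics & $-1$\\
triangle & $-t/4$\\
quadrilateral & $3-3t/4$\\
conic and two lines through a point & $-e/4$\\
four lines through a point & $3e$\\\hline
\end{tabular}
\end{center}
Here $t$ is the number of nodes at which the surface $C_v$ is not regular.
We set $e=1$ if the surface has a singularity of type $A_n$ ($n\geq 1$) at
the common point, and $e=0$ otherwise.

These quantities depend only on $v$ modulo $p^2$. This is clear for $t$.
At a planar triple point, the local equation is
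$\gamma(x,y)+p(\gamma_0+\gamma_1x+\gamma_2y+\cdots)$ with $\gamma$ of order
three, and $e=1$ exactly when $\gamma_0\equiv0$ and
$(\gamma_1,\gamma_2)\not\equiv0$ modulo $p$. At the vertex $P$ of four
lines, $e=1$ exactly when $(Q_1(P),Q_2(P))\not\equiv0$ modulo $p^2$.
Indeed, the tangent cone is then a reduced conic through four points, and
otherwise the embedding dimension is four. We use these criteria as the
definition when $\Delta(v)=0$.

\begin{proposition}\label{weight}
If $v$ is insoluble, then $w_p$ vanishes on all its models. If $v$ is
soluble of level $0$, then $\Orb_v(w_p)=1$.
\end{proposition}

\begin{proof}
Every fibre in the table has a smooth $\F_p$-point, which proves the first
claim. For the second, put $c=\#\Phi$ and $N_k=\#\{a\in\Phi:ka=s\}$. By
Proposition~\ref{models}(b), the first three rows contribute
\begin{equation}\label{rows}
N_4+\tfrac12(c-N_4)-\tfrac12(cN_2-N_4)=N_4+\tfrac c2(1-N_2).
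\end{equation}
This equals $1$ when $c\le3$. The other rows then contribute nothing:
three components can occur only for the types ${\rm I}_3$ and IV, where
the surface is regular, and ${\rm IV}^*$, where its singularity is $D_4$.

Suppose that the type is ${\rm I}_n^*$ and $c=4$. Keeping three or four
components gives a singularity $A_{n+2}$ or $A_{n+1}$, so $e=1$. Let $s_0$
be the sum of the elements of $\Phi$. If $s=s_0$, then (\ref{rows}) equals
$-2$, and there is one model with four components and none with three. If
$s\ne s_0$, then (\ref{rows}) equals $2$, and there are four models with
three components and none with four. In both cases the total is $1$.

There remains split type ${\rm I}_n$, with $\Phi=\Z/n\Z$. A multiset is
described, in exactly four ways, by a starting point $a$ and the
successive gaps $g_1,\ldots,g_4\ge0$, where $\sum g_i=n$. Its sum is
$4a+3g_1+2g_2+g_3$. The nodes correspond to the nonzero gaps, and the
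non-regular nodes to the gaps $\ge2$. The table is reproduced by
$$w_p=1-\tfrac12\nu_1-2\nu_2+2\nu_3-\tfrac14\nu_4,$$
where $\nu_1,\nu_2,\nu_3$ count the adjacent pairs, the opposite pairs,
and the triples of nonzero gaps, and $\nu_4$ counts such triples with a
marked gap $\ge2$. Hence, for $z^4=1$,
$$\sum_gw_p\,y^{\sum g_i}z^{3g_1+2g_2+g_3}=
\frac{1-(2+z+2z^2+z^3)y^2+2(1+z+z^2+z^3)y^3-(1+z+z^3)y^4}
{(1-y)(1-zy)(1-z^2y)(1-z^3y)}.$$
The right side is $1$ for $z\neq1$, and $(1+3y)/(1-y)$ for $z=1$. So for
each $n\ge1$, every class of $3g_1+2g_2+g_3$ modulo $4$ has total weight
$1$. With $d=\gcd(4,n)$, there are $4/d$ relevant classes, and $d$ choices
of $a$ for each $g$. Thus $\Orb_v(w_p)=\frac14\cdot d\cdot\frac4d=1$.
\end{proof}

\subsection{The weights at large primes}

Let $p>p_0$. We now modify $w_p$ so that the orbits of positive level
cancel. If $v\in V_{\Z_p}$ has integral fibre, let $\kappa(v)$ be the
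number of smooth $\F_p$-points $P$ of the fibre with $\O(4P)\cong\O(1)$.
Otherwise let $\kappa(v)=0$. Put
$$K_p(v)=\frac1{p+1}\sum_\theta\kappa(v_\theta).$$
The sum is over the $\theta\in\P^1(\F_p)$ whose member vanishes modulo
$p$, and $v_\theta$ is obtained from $v$ by dividing that member by $p$.
Let $\mathcal N_p$ be the set of $v$ with $p^4\mid I$ and $p^6\mid J$ whose
fibre is tacnodal with both components defined over $\F_p$. Define
$$\phi_p=w_p-w_p\one_{\mathcal N_p}-K_p.$$

\begin{lemma}\label{minimal}
We have $\Orb_v(\phi_p)=1$ if $v$ is soluble of level $0$, and
$\Orb_v(\phi_p)=0$ otherwise. Moreover, $\Orb_v(K_p)\le16$.
\end{lemma}

\begin{proof}
Let $b\le16$ be the number of $P\in C_v(\Q_p)$ with $\O(4P)\cong\O(1)$. A
point counted by $\kappa$ lifts uniquely to such a $P$, and the model is
then the unique Weierstrass model of $(C_v,P)$ of the given level. Hence
$\Orb_v(\kappa)=b$ at every level $\ell\ge0$. Each model of level $\ell-1$
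occurs as $v_\theta$ in exactly $p+1$ ways. So $\Orb_v(K_p)$ equals $b$ if
$\ell\ge1$, and $0$ if $\ell=0$.

The insoluble case and the case $\ell=0$ now follow from
Proposition~\ref{weight}. If $\ell\ge1$, then by
Proposition~\ref{models}(a) a model with $w_p\ne0$ has cuspidal or
tacnodal fibre. The tacnodal models lie in $\mathcal N_p$. The cuspidal
ones have $\kappa=1$, so there are $b$ of them, and they cancel against
$K_p$.
\end{proof}

We need two local facts. First, a rational planar singular point $P$ of a
fibre is singular on exactly one member $rQ_1+sQ_2$; we say that $P$ {\it
belongs to} $\theta=(r:s)$. The surface is non-regular at $P$ if and only
if
\begin{equation}\label{thick}
rQ_1(P)+sQ_2(P)\equiv0\pmod{p^2},
\end{equation}
for any lifts of $r,s,P$.

Second, on a residue class modulo $p$ with tacnodal fibre, the local
equation can be written as
$y^2=({\rm unit})(x^4+\alpha_2x^2+\alpha_3x+\alpha_4)$. The $\alpha_i$ are
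power series over $\Z_p$ in the coordinates centred at a point of the
class. Their differentials are independent modulo $p$, because quadrics
realize all $2$-jets at a point. The singularity fails to be a rational
double point exactly when $p^i\mid\alpha_i$ for all $i$. Thus, on the
classes that it meets,
\begin{equation}\label{tac}
\mathcal N_p=\{v:p^2\mid\alpha_2,\ p^3\mid\alpha_3,\ p^4\mid\alpha_4\}.
\end{equation}

For $\theta=(r:s)\in\P^1(\F_p)$, let
$L_\theta=\{(a,b)\in\Z_p^2:p\mid ra+sb\}$. We call $\psi:V_{\Z_p}\to\C$
{\it admissible} if $\psi=O(1)$ and $\psi=1+\sum_L\psi_L$, where $\psi_L$
is periodic modulo $L\otimes U_{\Z_p}$ and is supported as follows.
\begin{center}
\begin{tabular}{|c|p{10cm}|c|}\hline
$L$ & Support of $\psi_L$ & $\int|\psi_L|\ll$\\\hline\hline
$L_\theta$ & the member at $\theta$ has rank $\le2$ modulo $p$ & $p^{-3}$\\\hline
$p\Z_p^2$ & $Y_3$ modulo $p$ & $p^{-3}$\\\hline
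$pL_\theta$ & triangles and quadrilaterals with a rational non-regular node belonging to $\theta$ & $p^{-5}$\\\hline
$p^2\Z_p^2$ & $Y_5$ modulo $p$, or a conic and two lines through a non-regular point & $p^{-5}$\\\hline
$p^4\Z_p^2$ & $\mathcal N_p$ & $p^{-9}$\\\hline
\end{tabular}
\end{center}
We require $\psi_L=O(1)$, except that $\psi_{p\Z_p^2}$ may be $O(p)$ on
$Y_6$. All these constants are absolute. The last column then follows from
the codimensions listed above, (\ref{thick}), and (\ref{tac}).

Let $\chi_p$ be the indicator function of the complement of $Y_5$ modulo
$p$. Let $n_p(v)\le4$ be $\chi_p(v)$ times the number of $\F_p$-lines in
the fibre.

\begin{lemma}\label{flat}
The function $\phi_p^\flat=\phi_p+\frac12n_p$ is admissible.
\end{lemma}

\begin{proof}
Let $\psi_{L_\theta}$ be $-2$ or $-1$ if the member at $\theta$ is a split
or non-split form of rank $2$, respectively, and $0$ otherwise. By
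(\ref{thick}), the terms $-t/4$ and $-3t/4$ in $w_p$ are sums of functions
$\psi_{pL_\theta}$. The terms involving $e$, together with $-K_p$, form
$\psi_{p^2\Z_p^2}$. Take $\psi_{p^4\Z_p^2}=-w_p\one_{\mathcal N_p}$. What
is left of $\phi_p^\flat-1$ depends only on $v$ modulo $p$. It vanishes
off $Y_3$, since there $\phi_p^\flat$ equals $1$ on integral curves and on
a cubic and line, $-1$ on two rational conics, and $0$ on two conjugate
conics.
\end{proof}

\subsection{The weight at infinity}

Consider the Hesse plane
$$\c=\{(ax_1x_3+b(x_2^2+x_4^2),\ ax_2x_4+b(x_1^2+x_3^2))\}\subset V_\C.$$
We recall its classical properties (see \cite{Fi}). It is the fixed space
of a subgroup $\Theta\cong(\Z/4\Z)^2$ of $G_\C$, which has no nonzero
fixed vector in the Lie algebra $\g$. It meets every orbit with
$\Delta\ne0$. The map $(I,J):\c\to\C^2$ is finite, and is unramified where
$\Delta\ne0$. On $\c$, the discriminant is a constant multiple of
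$(ab(a^4-16b^4))^4$, and the nonzero points with $\Delta=0$ define
quadrilaterals.

By \cite[\S3.1]{BS}, the $\R$-soluble elements with $\Delta\ne0$ fall into
three open sets. Each contains one $G_\R$-orbit for every $(I,J)$ with the
appropriate sign of $\Delta$. Choose a point in the $i$-th set. The fixed
space of its stabilizer in $G_\C$ is a real plane conjugate to $\c$. Let
$D_i$ be the component of $\{\Delta\ne0\}$ in this real plane that
contains the point. The regions $\{\pm\Delta>0\}\subset\R^2$ are simply
connected, so $D_i$ maps bijectively onto one of them. Thus $D_i$ is a
fundamental set for $G_\R$.

Fix a Haar measure on $G_\R$ and a function $\beta\ge0$ in
$C_c^\infty(G_\R)$ of integral $1$. For soluble $v$ with $\Delta\neq0$,
let $\Psi(v)$ be the average of $\beta(g)$ over the finitely many $g$ with
$v\in\bigcup_igD_i$. Put $\Psi=0$ elsewhere. For such soluble $v$,
\begin{equation}\label{realorb}
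\int_{G_\R}\Psi(h^{-1}v)\,dh=1.
\end{equation}

Let $\QQ\subset V_\R$ be the locus of geometric quadrilaterals, a manifold
of codimension $4$, and let $\rho(v)$ be the distance from $v$ to $\QQ$.
Where $H\asymp1$, the function $\Psi$ is smooth off $\QQ$, and
\begin{equation}\label{deriv}
\partial^\alpha\Psi\ll_\alpha\rho^{-|\alpha|}.
\end{equation}
To see this, work over $\C$ near $(a_0x_1x_3,a_0x_2x_4)$, whose stabilizer
is a finite extension of a three-dimensional torus. There are analytic
coordinates
$$v=\exp(\mathsf X)\cdot(ax_1x_3+\tau_2x_2^2+\tau_4x_4^2,\
ax_2x_4+\tau_1x_1^2+\tau_3x_3^2),$$
with $\mathsf X$ in a complement to the Lie algebra of the torus, and
$|\Delta|\asymp|\tau_1\tau_2\tau_3\tau_4|$. On the support of $\Psi$ we
have $\rho\ll|\Delta|^{1/4}$, so $|\tau_i|\asymp\rho$ for all $i$. The
torus element that moves $\exp(-\mathsf X)v$ into $\c$ is analytic in the
ratios $\tau_i/(\tau_1\tau_2\tau_3\tau_4)^{1/4}$. This gives
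(\ref{deriv}). The same bounds hold separately for the parts of $\Psi$
with $\Delta>0$ and $\Delta<0$.

We say that a bounded, compactly supported function $W$ on $V_\R$ has {\it
exponent} $\eta$ if
$${\rm covol}(\Gamma)\sum_{v\in\Gamma}W(v)=\int W+O(Z^{-\eta})$$
whenever $Z\ge1$ and $\Gamma$ is a translate of a lattice with a basis of
vectors of length at most $1/Z$.

\begin{proposition}\label{exponent}
Let $k_0\ge0$ lie in $C_c^\infty(0,\infty)$, and let $W=\Psi\cdot k(H)$.
\begin{itemize}
\item[{\rm(a)}] If $k(t)$ is $k_0(t)$ or $k_0(t)\max\{1-t,0\}$, then $W$
has every exponent $\eta<2$.
\item[{\rm(b)}] If $k(t)=k_0(t)\one_{t<1}$, then $W$ has every exponent
$\eta<32/17$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Compare $W(v)$ with its mean on the lattice cell centred at $v$. The
cells within $O(1/Z)$ of $\QQ$ have total volume $O(Z^{-4})$. On a cell
meeting $|I|=1$, $|J|=2$, or $4I^3=-J^2$, the difference is
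$O(1/(\rho Z))$. These hypersurfaces are transversal to $\QQ$, so such
cells contribute $O(Z^{-2})$. On every other cell the difference is
$O((\rho Z)^{-2})$, and $\rho^{-2}$ is integrable.

(b) We follow Hlawka's method \cite{Hl}, in sixteen of the variables.
Separate the two signs of $\Delta$ and use a partition of unity. The
condition $H<1$ then becomes either $F_1<0$, or $F_1<0$ and $F_2<0$, with
$F_i\in\{\pm I-1,\pm J-2\}$. In the first case $dF_1\ne0$ by Euler's
identity. The second case occurs only near $(I,J)=(-1,\pm2)$, where
$\Delta\ne0$, so that $dF_1$ and $dF_2$ are independent.

Let $F_0$ be a nonzero linear combination of the $F_i$ that occur, and let
$v$ be in the closure of the support. Then $v$ and $\xi=dF_0(v)\ne0$ are
fixed by a conjugate of $\Theta$. Let $V'$ be the sum of the nontrivial
eigenspaces of this conjugate. The dual of $V$ is $V$ twisted by inverse
transpose, so $\xi$ defines a smooth curve or a quadrilateral, and
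$\dim\g\xi\ge15$. Invariance of $F_0$ gives
$d^2F_0(\mathsf Xv,y)=-\xi(\mathsf Xy)$ for $\mathsf X\in\g$. Hence
$d^2F_0$ has rank at least $15$ on $V'$, and $V'\subset\ker dF_1$. So there
is a sixteen-dimensional subspace on which the bordered Hessian
\begin{equation}\label{border}
\begin{pmatrix}d^2F_0&dF_1\\dF_1^t&0\end{pmatrix}
\end{equation}
is nonsingular. By passing to cosets of a sublattice, we may assume that
$\Gamma$ has a reduced basis with all lengths $\asymp1/Z$. By compactness,
the subspace can then be chosen, locally in $(v,F_0)$, to be spanned by
bounded integer combinations of this basis, with (\ref{border}) uniformly
nonsingular.

Put $\Lambda_0=Z^{32/17}$. Remove smoothly the region
$\rho<Z^{-1/2+\epsilon}$, at a cost of $O(Z^{-2+4\epsilon})$. Bound
$\one_{y<0}$ above and below, on the relevant range, by nonnegative smooth
functions $u$ with transition width $1/\Lambda_0$. This changes the
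integral by $O(1/\Lambda_0)$. We may arrange that
$\hat u^{(j)}(\lambda)\ll(1+|\lambda|)^{-1-j}(1+|\lambda|/\Lambda_0)^{-n}$
for all $j$ and $n$. Expand $u(F_i)$ by Fourier inversion, and decompose
the frequencies smoothly into dyadic ranges, say with
$|\lambda_2|\ll|\lambda_1|\asymp\Lambda$. The ranges
$\Lambda>\Lambda_0Z^\epsilon$ are negligible. For
$\Lambda\le Z^{1-\epsilon}$, Poisson summation shows that the sum and the
integral differ negligibly.

For the other $\Lambda$, fix $\lambda_2$ and write $\lambda_1=\Lambda t$.
Cut each dyadic shell in $\rho$ smoothly into $O(\rho^{-16})$ boxes of side
$\rho$, and the range of $t$ into $O(\rho^{-1})$ intervals of length
$\rho$. On each piece, apply Poisson summation in the sixteen chosen
directions. All but $O((1+\rho\Lambda/Z)^{16})$ frequencies are
negligible. By stationary phase and (\ref{border}), each integral in $t$
and these sixteen variables is $O(\Lambda^{-17/2})$. The other four
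directions give a factor $\rho^4$. Up to a logarithm from $\lambda_2$, the
shell therefore contributes
$$\ll\rho^{-13}\Lambda^{-17/2}(1+\rho\Lambda/Z)^{16}
\ll Z^{-2}+\Lambda^{15/2}Z^{-16}\ll Z^{-32/17+8\epsilon}$$
to the normalized sum, and likewise to the integral.
\end{proof}

\section{A sieve that saves the square of the side length}

Let $T\ge2$. In this section, a {\it cube} is an axis-parallel cube of side
$Z\ge1$ within distance $T^{O(1)}$ of the origin. All varieties are
defined by boundedly many equations of bounded degree. We freely use the
trivial bounds: a variety of codimension $c$ contains a proportion
$O(Z^{-c})$ of the integer points of a cube, and a variety of codimension
$c$ over $\F_p$ contains the reductions of a proportion
$O((1/p+1/Z)^c)$.

\subsection{Three estimates in cubes}

The first estimate is the geometric sieve of \cite{Ek,Bh} in codimension
three, in the uniform form that we need.

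\begin{lemma}\label{ekedahl}
Let $\mathcal Y\subset\mathbb A^n_\Z$ have equations with coefficients of
size $T^{O(1)}$. Suppose that it has codimension $\ge3$ over $\Q$, and
codimension $\ge2$ modulo each prime in a set $\mathcal P$. Then
$O(Z^{n-2}T^\epsilon)$ points of a cube lie in $\mathcal Y$ modulo some
$p\in\mathcal P$ with $p\gg Z$.
\end{lemma}

\begin{proof}
After a bounded unimodular change of variables, Noether normalization
gives polynomials $P_i(x_1,\ldots,x_{n-3},x_i)$ in the ideal of
$\mathcal Y$, for $i=n-2,n-1,n$, whose leading coefficients in $x_i$ are
nonzero integers. Their degrees are bounded, so by Cramer's rule their
coefficients may be taken of size $T^{O(1)}$. The trivial bounds handle
the $O(\log T)$ primes dividing the leading coefficients, and also the
points where all three $P_i$ vanish. If $P_i\ne0$, then its $n-2$
arguments leave $O(\log T)$ choices for $p$. Each choice leaves $O(1)$
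values for the other two coordinates.
\end{proof}

A {\it product lattice} is a set $\Gamma=v_0+L_0\otimes\Lambda$, where
$v_0\in V_\Z$, and $L_0\subset\Z^2$ and $\Lambda\subset U_\Z$ have finite
index. We fix bases $e_1,e_2$ of $L_0$ and $u_1,\ldots,u_{10}$ of
$\Lambda$. We assume that these bases and $v_0$ have size $T^{O(1)}$, and
we take cubes with respect to the basis $e_i\otimes u_k$.

For $L\subset L_0$, let $\lambda_1(L)\le\lambda_2(L)$ be the successive
minima for the $\ell^1$-norm in the basis $e_1,e_2$. They are attained by
a basis of $L$, and $[L_0:L]\le\lambda_1\lambda_2\ll[L_0:L]$. If $p$ does
not divide the index of $\Gamma$, we regard $L_\theta$ as a sublattice of
$L_0$. For $R<p$, there are $O(R^2)$ values of $\theta$ with
$\lambda_1(L_\theta)\le R$.

\begin{lemma}\label{key}
A cube in $\Gamma$ contains $O(Z^{18}T^\epsilon)$ points $v$ with the
following property: for some $p>p_0$ not dividing the index of $\Gamma$,
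and some $\theta\in\P^1(\F_p)$ with $\lambda_2(L_\theta)>Z$, the member of
$v$ at $\theta$ has rank at most $2$ modulo $p$.
\end{lemma}

\begin{proof}
Write $v=e_1\otimes C+e_2\otimes D$. Let $(-s,r)$ be a shortest vector of
$L_\theta$, of length $R$. It is primitive, the member at $\theta$ is
$rC+sD$, and $p\gg RZ$.

Suppose first that $R\le Z$. For fixed $(r,s)$, the form $rC+sD$ lies in a
cube of side $O(RZ)$ in a translate of $\Lambda$, and takes each value
$O((Z/R)^{10})$ times. By Lemma~\ref{ekedahl}, $O((RZ)^8T^\epsilon)$ values
have rank $\le2$ modulo a prime $p\gg RZ$. The total is
$\ll Z^{18}T^\epsilon\sum_{(r,s)}R^{-2}\ll Z^{18}T^\epsilon$.

Suppose now that $R>Z$. The forms of rank $\le2$ make up a sixfold in
$\P(U)=\P^9$. Its Chow form is a polynomial $\mathcal T(v,Q)$, for
$Q\in U$, that vanishes exactly when
$$\Sigma(v,Q)=\{(r:s:t)\in\P^2:{\rm rank}(rC+sD+tQ)\le2\}$$
is nonempty. It is unchanged by $v\mapsto v+x\otimes Q$. Let $\mathcal Z$
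be the variety of pairs having a member of rank $\le2$; it is irreducible
of codimension $2$. The join of a line with the sixfold is a proper subset
of $\P^9$, and this has two consequences. First, $\mathcal Z$ is the common
zero set of all the $\mathcal T(\cdot,Q)$. Second, for generic $Q$, the
closed subset $\mathcal Z_Q\subset\mathcal Z$ where $\Sigma(v,Q)$ is
infinite is proper.

We may therefore choose $Q',Q''\in\Lambda$, with bounded coordinates, so
that $\mathcal T(\cdot,Q')$ and $\mathcal T(\cdot,Q'')$ are coprime, and
$\mathcal Z_{Q'}$ and $\mathcal Z_{Q''}$ have codimension $\ge3$. By the
trivial bound and Lemma~\ref{ekedahl}, it remains to count, for $Q=Q'$ and
$Q=Q''$, the $v$ with $\mathcal T(v,Q)\ne0$ and $v\notin\mathcal Z_Q$
modulo $p$.

Cover the cube by $O(Z^{18})$ sets $\{v_1+x\otimes Q:x\in L_0,\ |x|\ll Z\}$.
On each, $p$ divides the fixed nonzero integer $\mathcal T(v_1,Q)$, so
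there are $O(\log T)$ choices of $p$. For each $p$, the point
$(r:s:rx_1+sx_2)$ is one of the $O(1)$ points of $\Sigma(v_1,Q)$ modulo
$p$. This point determines $\theta$ and the class of $x$ modulo
$L_\theta$. Since $R>Z$, that class contains $O(1)$ vectors with
$|x|\ll Z$.
\end{proof}

\begin{lemma}\label{red}
A cube in $V_\Z$, taken in the standard basis, contains
$O(Z^{18}T^\epsilon)$ points that are not irreducible.
\end{lemma}

\begin{proof}
We may discard $Y$. Off $Y$, a quartic $f_v$ with $\Delta=0$ has a unique
repeated root. So we may assume that $f_v(r,s)=0$ with $r,s$ coprime. Put
$R=|r|+|s|$.

A cube of side $Z'$ in $U_\Z$ contains $O(Z'^8T^\epsilon)$ singular forms.
Indeed, the $3\times3$ minors of a singular form satisfy
$M_{33}M_{44}=M_{34}^2$. If $M_{34}$ and the upper left $2\times2$ minor
are nonzero, then the divisor bound leaves $O(T^\epsilon)$ values of
$(a_{33},a_{44})$ once the other entries are fixed. The remaining singular
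forms have codimension $2$. The case $R\le Z$ now follows as in
Lemma~\ref{key}.

For $R>Z$, write $f_v=(a_{44}x+b_{44}y)f_3+f_4$, where $f_3$ and $f_4$ do
not involve $a_{44},b_{44}$. Let $P={\rm Res}(f_3,f_4){\rm Disc}(f_3)$, a
nonzero polynomial. If $P(v)\ne0$, then $f_3(r,s)$ divides $P(v)$. By
Evertse \cite{Ev}, an integral binary cubic form with nonzero discriminant
takes values composed of $n$ given primes at no more than
$2\cdot7^{27(2n+3)}$ coprime pairs. So the other eighteen coordinates leave
$O(T^\epsilon)$ choices of $(r,s)$. Each choice determines
$ra_{44}+sb_{44}$, and so leaves $O(1)$ values of $(a_{44},b_{44})$.

The same argument applies to any fixed $\SL_4(\Z)$-translate of $P$. The
greatest common divisor of all the translates is $\SL_4$-invariant and
independent of $a_{44},b_{44}$, hence constant. So finitely many
translates have a common zero set of codimension $\ge2$, and the trivial
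bound finishes the proof.
\end{proof}

\subsection{Sums of admissible functions}

Let $\Gamma$ be a product lattice. An {\it admissible system} on $\Gamma$
is a family $(\psi_p)_{p\in\mathcal P}$, indexed by a set of primes
$p>p_0$, in which each $\psi_p$ is of one of two kinds.
\begin{itemize}
\item[(1)] The prime $p$ does not divide the index of $\Gamma$, and
$\psi_p$ is admissible.
\item[(2)] The function $1-\psi_p$ is the indicator of a subvariety of
codimension $\ge3$ in the affine space $\Gamma/p(L_0\otimes\Lambda)$. We
allow $O(\log T)$ such primes, and we write $\psi_p=1+\psi_{p,L}$ with
$L=pL_0$.
\end{itemize}
Let $\mu_p$ denote the mean over the $p$-adic closure of $\Gamma$.

\begin{theorem}\label{sieve}
Let $W$ have exponent $\eta$. Let $g\in\GL(V_\R)$ satisfy
$\|g^{-1}\|\ll T^5$ and $|g(e_i\otimes u_k)|\le1/Z$ for all $i,k$, where
$Z\ge1$. Put $\V={\rm covol}(g\Gamma)^{-1}$. Then, uniformly in $\Gamma$,
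$g$, and the admissible system,
$$\sum_{v\in\Gamma\setminus Y}W(gv)\prod_p\psi_p(v)
=\V\Bigl(\int W\cdot\prod_p\mu_p(\psi_p)+O(T^\epsilon Z^{-\eta})\Bigr).$$
\end{theorem}

\begin{proof}
Since $\lambda_2(L_\theta)\ll p/\lambda_1(L_\theta)$, we have
$\sum_\theta\lambda_2(L_\theta)^\eta\ll p^{1+\eta/2}$. The table in \S2.2
then gives $\sum_L\mu_p(|\psi_{p,L}|)\lambda_2(L)^\eta\ll p^{\eta/2-2}$.
We take $p_0$ so large that
\begin{equation}\label{half}
\sum_{p}\sum_L\mu_p(|\psi_{p,L}|)\lambda_2(L)^\eta\le\tfrac12.
\end{equation}
We show that the error is at most $K\V T^\epsilon Z^{-\eta}$, for a
suitable constant $K$, by induction on $\lfloor\log_2Z\rfloor$. We use the
Buchstab identity
\begin{equation}\label{buch}
\prod_p\psi_p=1+\sum_p\sum_{\lambda_2(L)\le Z}\psi_{p,L}\prod_{q>p}\psi_q
+\sum_pR_p\prod_{q>p}\psi_q,\qquad R_p=\sum_{\lambda_2(L)>Z}\psi_{p,L},
\end{equation}
and the same identity for the means.

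The term $1$ gives an error $O(\V Z^{-\eta})$, because $W$ has exponent
$\eta$ and $Y$ has codimension $2$. In the second term, split $\Gamma$ into
cosets of $L\otimes\Lambda$, on which $\psi_{p,L}$ is constant. The
induction hypothesis applies to each coset, with $Z/\lambda_2(L)$ in place
of $Z$. By (\ref{half}), the errors total at most
$\frac12K\V T^\epsilon Z^{-\eta}$. Again by (\ref{half}), the mean of the
third term is $O(Z^{-\eta})$.

It remains to bound the sum of the third term, independently of $K$. If
$v\notin Y$, then the primes with $\psi_q(v)\ne1$ of the first kind divide
a nonzero integer of size $T^{O(1)}$. So the products in (\ref{buch}) are
$O(T^\epsilon)$. The support of $W(gv)$ is covered by $O(\V Z^{-20})$
cubes. It is thus enough to prove, for each cube, that
\begin{equation}\label{rem}
\sum_p\sum_{v\notin Y}|R_p(v)|\ll Z^{18}T^\epsilon.
\end{equation}

A prime of the second kind contributes only if $p>Z$, and then contributes
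$O(Z^{17})$. Consider the primes $p>Z$ of the first kind. By Lemmas
\ref{ekedahl} and \ref{key}, the supports of the $R_p$ together contain
$O(Z^{18}T^\epsilon)$ points, and each $v\notin Y$ lies in $O(\log T)$ of
these supports. If $p>Z^2$, then $R_p=\psi_p-1=O(1)$. If $Z<p\le Z^2$,
then $R_p$ is $O(1)$ off $Y_6$ and $O(p)$ on $Y_6$, and $Y_6$ contributes
$\ll\sum_{p\le Z^2}pZ^{14}\ll Z^{18}$.

Finally, let $p\le Z$ and $Z'=Z/p$. Only the last three rows of the table
occur in $R_p$. We check that each contributes $O(Z^{18}/p)$.

{\it The lattices $pL_\theta$.} Here $\lambda_2(L_\theta)>Z'$, so
$\lambda_1(L_\theta)\ll p/Z'$. By $\GL_2(\F_p)$-symmetry, each $\theta$
accounts for $O(p^{16})$ pairs consisting of a residue class and a node
$P$. Choose $k$ with $u_k(P)\not\equiv0$. Within the class, and for fixed
values of the other eighteen coordinates, (\ref{thick}) confines the two
coordinates indexed by $k$ to a coset of $L_\theta$. The contribution is
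therefore
$$\ll p^{16}Z'^{18}\sum_\theta\bigl(1+Z'/\lambda_1(L_\theta)\bigr)
\ll p^{17}Z'^{18}=Z^{18}/p.$$

{\it The lattice $p^2\Z_p^2$.} Here $Z<p^2$. By (\ref{thick}), the
contribution is $\ll p^{16}Z'^{19}+p^{15}Z'^{20}\ll Z^{18}/p$.

{\it The lattice $p^4\Z_p^2$.} Here $p^j\le Z<p^{j+1}$ with $j=1$, $2$, or
$3$. By (\ref{tac}), the classes modulo $p^j$ that meet $\mathcal N_p$ have
density $\ll p^{-3}$, $p^{-6}$, or $p^{-8}$, respectively. In each class,
the next $p$-adic digit satisfies $3$, $2$, or $1$ independent linear
congruences. The contribution is $\ll Z^{17}$, $Z^{18}/p^2$, or
$Z^{19}/p^5$, and each of these is at most $Z^{18}/p$.

Summing over $p\le Z$ proves (\ref{rem}).
\end{proof}

\section{The number of $4$-Selmer elements of elliptic curves having bounded height}

We first pass to minimal invariants. Those of $E_{A,B}$ are
$(-3u^4A,-27u^6B)$, where $u$ takes finitely many values, determined by
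congruences at $2$ and $3$. After splitting $F$ into finitely many
families, we may assume that $u$ is constant. Then $H(I,J)$ is a constant
multiple of $H(E)$.

For $p\le p_0$, the conditions defining $F$ cut out a compact open set of
minimal invariants in $\Z_p^2$. Let $\phi_p=\phi_p^\flat$ be $w_p$ times
the indicator of this set. The product of these finitely many functions is
periodic modulo some fixed $N$. Put $\phi=\prod_p\phi_p$. Our aim is the
following theorem.

\begin{theorem}\label{count}
Let $W=\Psi\cdot k(H)$ be as in Proposition $\ref{exponent}$, with
exponent $\eta$. Then there is a constant $c_k$ such that
$$\int_{G_\Z\backslash G_\R}\sum_{v\in V_\Z^\irr}\phi(v)W(T^{-1}h^{-1}v)\,dh
=c_kT^{20}+O(T^{20-\eta+\epsilon}).$$
\end{theorem}

\subsection{Reduction theory and the cusp}

We have $G_\Z\backslash G_\R=\SL_2(\Z)\backslash\SL_2(\R)\times
\SL_4(\Z)\backslash\SL_4(\R)$. Represent $h=(h_2,h_4)$ in the Siegel set of
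\cite[\S3.1]{BS}. Its torus coordinates are $s_1,\ldots,s_4\gg1$, and Haar
measure has density $\delta=s_1^{-2}s_2^{-12}s_3^{-8}s_4^{-12}$ with
respect to $d^\times s$. Put
$$(t_1,t_2,t_3,t_4)=\Bigl(\frac1{s_2^3s_3s_4},\frac{s_2}{s_3s_4},
\frac{s_2s_3}{s_4},s_2s_3s_4^3\Bigr),\qquad\sigma(h)=s_1t_1^{-2}.$$
For the norms $|h^{-1}\cdot|$, the standard bases are nearly orthogonal.
The basis of $\Z^2$ has lengths $\asymp s_1,s_1^{-1}$, and the linear form
$x_i$ has length $\asymp t_i^{-1}$. Thus $|h^{-1}v|\ll T$ means that
$a_{ij}\ll Tt_it_j/s_1$ and $b_{ij}\ll Ts_1t_it_j$. The shortest side of
this box is $\asymp T/\sigma$, and $\|h\|\ll\sigma^3$. Since
$\delta\ll\sigma^{-2}$, we have
\begin{equation}\label{moment}
\int\sigma(h)^{\alpha}\,dh<\infty\qquad\text{for every }\alpha<2.
\end{equation}

\begin{lemma}\label{cusp}
We have
$\displaystyle\int_{\sigma(h)\gg T}\#\{v\in V_\Z^\irr:|h^{-1}v|\ll T\}\,dh
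\ll T^{18+\epsilon}$.
\end{lemma}

\begin{proof}
The points with $a_{11}=0$ are divided into fourteen cases in
\cite[Table~1]{BS}. Every case but the first is shown there to contribute
$O(T^{18+\epsilon})$. In the first case, and also when $a_{11}\ne0$, all
sides of the box other than that of $a_{11}$ are $\gg1$. The number of
points is then $O(T^{19}\sigma)$, and (\ref{moment}) applies.
\end{proof}

\subsection{A tail estimate}

Let $m(E)$ be the product of the primes $p>p_0$ at which the minimal
regular model of $E$ has geometrically reducible special fibre.

\begin{proposition}\label{tail}
The sum of $\#S_4(E)$, over the curves with $H(E)\ll T^{24}$ and
$m(E)\ge T^2$, is $O(T^{18+\epsilon})$.
\end{proposition}

\begin{proof}
There are $O(T^{12})$ curves with a rational point of order $2$. For them,
$\#S_4(E)\le\#S_2(E)^2\ll T^\epsilon$ by descent via a $2$-isogeny. We
discard these curves.

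We first count the curves themselves. Write $m=m(E)$ and $P(x)=x^3+Ax+B$.
By Tate's algorithm, there is an $r$ modulo $m$ with $m\mid P'(r)$ and
$m^2\mid P(r)$. So each $m\le T^8$ gives $O(T^{20}/m^2+T^8)$ curves. If
$m>T^8$, then $nm^2-27B^2=4A^3$ with $0<|n|\ll T^8$. For fixed $n$ and
$A\ne0$, this has $O(T^\epsilon)$ solutions in our range. In all, there
are $O(T^{18})$ curves.

By \cite[Theorem 3]{ST}, the number of $\mathrm{PGL}_2(\Z)$-classes of
integral binary quartic forms of height less than $X$, with Galois group
$A_4$ or $S_4$, and with $n^2\mid\Delta$ for some $n\ge M$, is
$O(X^{5/6+\epsilon}/M+X^{11/15+\epsilon})$. Nonzero $2$-Selmer elements of
our curves are represented by such forms. Hence the sum of $\#S_2(E)$ over
our curves is $O(T^{18+\epsilon})$.

Let $S'(E)$ be the kernel of
$S_4(E)\to\prod_{p\mid m}E(\Q_p)/4E(\Q_p)$. Its index is at most
$16^{\omega(m)}\ll T^\epsilon$, and at most $\#S_2(E)$ of its elements are
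not irreducible. It therefore suffices to count the irreducible elements
of $S'(E)$.

At $p\mid m$, take a minimal equation $y^2=x^3+a_2x^2+a_4x+a_6$ with
$p\mid a_4$ and $p^2\mid a_6$. Embed it by $(1:x:x^2:y)$, replace $x_1$ by
$x_1/p$, and multiply the first quadric by $p$, as in \cite[\S3.6]{BS}.
This shows that the trivial class has the model
$$\bigl(x_1x_3-px_2^2,\ \ x_2x_3+a_2x_2^2+p^{-1}a_4x_1x_2+p^{-2}a_6x_1^2-x_4^2\bigr),$$
whose first member has rank $2$ modulo $p$. At the other primes, a model
of level $0$ exists by \cite[Theorem 1.1]{CFS}. For $v\in V_\Z\setminus Y$,
let $n(v)$ be the product of the $p>p_0$ at which $v$ has an
$\F_p$-rational member of rank $\le2$. Since $G$ has class number one,
each element of $S'(E)$ has a representative $v\in V_\Z$ with
$H(v)\ll T^{24}$ and $n(v)\ge T^2$.

Let $W_0\ge0$ be smooth, compactly supported, and equal to $1$ on a large
ball. Using the fundamental sets $D_i$, we see that the number of orbits
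to be counted is
$$\ll\int_{G_\Z\backslash G_\R}\sum_{v\in V_\Z^\irr,\ n(v)\ge T^2}W_0(T^{-1}h^{-1}v)\,dh.$$
By Lemma~\ref{cusp}, we may assume that $\sigma(h)\le cT$ for a small
constant $c$. We have $n(v)\le T^{C}$ for some constant $C$. Choose a
smooth $\varpi:\R\to[0,1]$ that equals $1$ on $[2\log T,C\log T]$, is
supported within distance $1$ of this interval, and has
$\|\hat\varpi\|_1\ll\log T$.

The function $n(v)^{it}$ is a product of admissible functions, uniformly
in $t\in\R$. Indeed, take $\psi_{L_\theta}$ to be $p^{it}-1$ times the
indicator of the first row of the table, and correct on $Y_3$. Apply
Theorem~\ref{sieve} with $Z\asymp T/\sigma(h)$, and integrate against
$\hat\varpi$. Each prime divides $n(v)$ with density $O(p^{-2})$, so
$$\sum_{v\notin Y}W_0(T^{-1}h^{-1}v)\varpi(\log n(v))
\ll T^{20}\sum_{n\gg T^2}n^{-2+\epsilon}+T^{20-\eta+\epsilon}\sigma(h)^\eta.$$
By (\ref{moment}), the integral is $O(T^{20-\eta+\epsilon})$. Enlarging
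$p_0$ changes $m(E)$ only by a bounded factor, so here we may take $\eta$
arbitrarily close to $2$.
\end{proof}

\subsection{Counting pairs that contain a line modulo $m$}

We now prove Theorem~\ref{count}. Let $m$ run over the squarefree products
of primes $p>p_0$. A {\it line modulo $m$} is a lattice $M\subset\Z^4$ with
$\Z^4/M\cong(\Z/m\Z)^2$; there are $O(m^{4+\epsilon})$ of them. Let
$\Lambda_M\subset U_\Z$ be the lattice of forms whose restriction to $M$ is
divisible by $m$. It has index $m^3$. Since
$\phi_p=\phi_p^\flat-\frac12n_p$, we have
\begin{equation}\label{expand}
\phi=\sum_m(-\tfrac12)^{\omega(m)}\sum_M\one_{\Z^2\otimes\Lambda_M}\,\phi^{(m)},
\qquad\phi^{(m)}=\prod_{p\mid m}\chi_p\prod_{p\nmid m}\phi_p^\flat.
\end{equation}
For $v\notin Y$ of size $T^{O(1)}$, the absolute values of the terms sum to
$O(T^\epsilon)$.

Let $\gamma_M\in\SL_4(\R)$ be the substitution taking a form $Q$ to
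$m^{-1}Q|_M$, written in an oriented basis of $M$. Put $h'=\gamma_Mh$, and
let $M'$ be the lattice $m\Z^4$ written in that basis. The pairs $(h,M)$
form a finite cover of $G_\Z\backslash G_\R$, and
\begin{equation}\label{invol}
(h,M)\longmapsto(h',M')
\end{equation}
is a measure-preserving involution of this cover. It fixes $h_2$, and
$h'^{-1}\Lambda_{M'}=h^{-1}\Lambda_M$. Put
$\sigma^*=\max\{\sigma(h),\sigma(h')\}$, and let $c>0$ be a small constant.
We insert (\ref{expand}) into the integral and distinguish four ranges.

\medskip\noindent{\it Range 1: $m>T^2$.}
Take absolute values and unfold, using (\ref{realorb}). Only locally
soluble classes occur, because $w_p$, $K_p$, and $n_p$ vanish on insoluble
models. Consider a class in $S_4(E)$ having level $\ell_p$ at $p$, and put
$d=\prod p^{\ell_p}$. By Proposition~\ref{models}(c) and
Lemma~\ref{minimal}, its total weight is $O(d^4T^\epsilon)$. Every prime
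that divides $m$ but not $d$ divides $m(E)$. Hence $m(E)\ge T^2/d$, while
$H(E)\ll T^{24}/d^{12}$. Proposition~\ref{tail}, applied with $T/\sqrt d$,
bounds this range by $T^{18+\epsilon}\sum_dd^{4-9}\ll T^{18+\epsilon}$.

From now on, $m\le T^2$.

\medskip\noindent{\it Range 2: $\sigma^*\le cT/\sqrt m$.}
By Lemma~\ref{red}, we may extend the sum to all $v\notin Y$, at a total
cost of $\int_{\sigma\ll T}T^{18+\epsilon}\sigma^2\,dh\ll T^{18+\epsilon}$.

Let $M^\perp$ be the lattice of integral linear forms that are divisible
by $m$ on $M$. For the norm defined by $h$, its successive minima are
$\asymp\sqrt m/t_i'$, where $t_i'=t_i(h')$. The lattice $\Lambda_M$
contains $lx_j$ for all $l\in M^\perp$ and all $j$. So it has a basis of
vectors of length $O(\sqrt m/(t_1t_1'))$. We may therefore take
$g=T^{-1}h^{-1}$ and $Z\asymp T/(\sqrt m\,\sigma^*)$ in
Theorem~\ref{sieve}, for each coset of $N\Z^2\otimes\Lambda_M$ in
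$\Z^2\otimes\Lambda_M$.

For $p\mid m$, the function $\chi_p$ is of the second kind. Indeed, the
pairs containing a given line form a space of dimension $14$. Those in
$Y_5$ that define curves have dimension at most $15-4=11$, since a curve
contains finitely many lines. Those that do not define curves are
dependent or have a common factor, and have dimension at most $9$.

The sum over $v$ is thus
$$T^{20}m^{-6}\Bigl(b_m+O\bigl(T^\epsilon(\sqrt m\,\sigma^*/T)^\eta\bigr)\Bigr),$$
where $b_m=O(1)$ is independent of $h$, $M$, and $T$. By (\ref{moment}) and
(\ref{invol}), we have $\int\sum_M(\sigma^*)^\eta\,dh\ll m^{4+\epsilon}$. So
the errors total
$\ll T^{20-\eta+\epsilon}\sum_mm^{\eta/2-2}\ll T^{20-\eta+\epsilon}$. The
same bound allows us to extend the main term to all $(h,M)$, and then to
all $m$. This gives $c_kT^{20}$.

\medskip\noindent{\it Range 3: $\sigma^*>T$.}
If $\sigma(h)>T$, we apply Lemma~\ref{cusp}. If $\sigma(h')>T$, we first
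apply (\ref{invol}), which replaces $v$ by the irreducible integral element
$v'=\gamma_Mv$. To conclude by Lemma~\ref{cusp}, we need each $v'$ to arise
from only $O(T^\epsilon)$ pairs $(m,M')$. Since $m\mid\Delta(v')$, it
suffices to show that $v'$ defines a curve modulo each $p\mid m$.

Take the line to be $x_3=x_4=0$. Then
$$Q_j=pq_j(x_1,x_2)+\beta_j+q_j'(x_3,x_4),\qquad Q_j'=q_j+\beta_j+pq_j',$$
where $\beta_j$ is bilinear in $(x_1,x_2)$ and $(x_3,x_4)$. Suppose that
$v'$ does not define a curve modulo $p$. Then neither does its degeneration
$(\beta_1,\beta_2)$, so the $\beta_j$ are dependent or share a linear
factor. But the $\beta_j$ give the Jacobian matrix of $v$ along the line.
This matrix is then either singular along the whole line or zero at some
point of it. Both cases contradict $\chi_p(v)=1$. So this range
contributes $O(T^{18+\epsilon})$.

\medskip\noindent{\it Range 4: $cT/\sqrt m<\sigma^*\le T$.}
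Restrict to a dyadic range $m\asymp m_0$, and put $Z=T/\sqrt{m_0}$. We
bound the weights by $O(T^\epsilon)$ and count the pairs
$Q_1,Q_2\in\Lambda_M$ with
$$\det Q_1\ne0,\qquad|h_4^{-1}Q_1|\ll T/s_1,\qquad|h_4^{-1}Q_2|\ll Ts_1.$$

We first count $Q_2$. Reduced bases of the integral linear forms and of
$M^\perp$ define two flags. Choose a rational basis $y_1,\ldots,y_4$
adapted to both. Then, for some permutation $\pi$, each $y_i$ lies in the
span of the integral linear forms of length $O(1/t_i)$, and also in the
span of the elements of $M^\perp$ of length $O(\sqrt m/t'_{\pi(i)})$. So
$y_iy_j$ lies in the span of the elements of $\Lambda_M$ of length
$$\ll\sqrt m\,\min\bigl\{(t_it'_{\pi(j)})^{-1},(t_jt'_{\pi(i)})^{-1}\bigr\}
\le\sqrt m\,\bigl(t_it_jt'_{\pi(i)}t'_{\pi(j)}\bigr)^{-1/2}.$$
These ten numbers, in increasing order, bound the successive minima of
$\Lambda_M$. The number of $Q_2$ is therefore
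$$\ll\frac{(Ts_1)^{10}}{m^3}\sqrt{\Omega(h)\Omega(h')},\qquad
\Omega(h)=\prod_{i\le j}\max\Bigl\{1,\frac1{Zs_1t_it_j}\Bigr\}.$$
We have $\Omega(h)\ll1$ when $\sigma(h)\ll Z$. In the present range, it
follows that $\sqrt{\Omega(h)\Omega(h')}\ll\Omega^*(h)+\Omega^*(h')$, where
$\Omega^*$ is $\Omega$ restricted to $Z\ll\sigma\le T$. The conditions on
$Q_1$ are preserved by (\ref{invol}), so the two terms contribute equally.
The whole contribution is thus
\begin{equation}\label{four}
\ll T^\epsilon\int\frac{(Ts_1)^{10}}{m_0^3}\,\Omega^*(h)
\sum_{Q_1}\sum_{m\asymp m_0}\#\{M:Q_1\in\Lambda_M\}\,dh.
\end{equation}

A quadric over $\F_p$ contains $O(p)$ lines if it is nonsingular, $O(p^2)$
lines if it is nonzero, and $O(p^4)$ lines in any case. Let $n$ be the
content of $Q_1$. The sum over $m$ is then
$$\ll T^\epsilon n^2\sum_{m\asymp m_0}m\gcd(m,16\det Q_1)\ll T^\epsilon n^2m_0^2.$$
All sides of the box containing $Q_1$ are $\gg1$. Since $\det Q_1\ne0$, the
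sides for $a_{14}$ and $a_{23}$ are $\gg n$, and hence so are those for
$a_{24},a_{33},a_{34},a_{44}$. So $O((T/s_1)^{10}n^{-6})$ of the forms have
content $n$. Therefore (\ref{four}) is
$\ll T^{20+\epsilon}m_0^{-1}\int\Omega^*\,dh$.

We claim that $\delta\,\Omega^*\ll Z^{-2}$. In the ten monomials
$(t_it_j)^{-1}$, the positive exponents of $s_2$, $s_3$, $s_4$ add up to
$12$, $6$, $12$. So $\delta$ times any subproduct of the
$(s_1t_it_j)^{-1}$ is $O(1)$. This proves the claim when at least two
factors of $\Omega$ exceed $1$. Otherwise
$\Omega^*\ll\sigma/Z\ll(\sigma/Z)^2$, and we use $\delta\ll\sigma^{-2}$.
Since each $s_i$ is $O(T)$, we obtain $\int\Omega^*\,dh\ll T^\epsilon Z^{-2}$.
Thus (\ref{four}) is $O(T^{18+\epsilon})$. This completes the proof of
Theorem~\ref{count}. $\Box$

\subsection{The proof of the main theorem (Theorem \ref{cong})}

Unfold the integral in Theorem~\ref{count}. Since $G$ has class number
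one, an irreducible $G_\Q$-orbit with representative $v$ contributes
$$\frac1{\#{\rm Stab}_{G_\Q}(v)}\int_{G_\R}W(T^{-1}h^{-1}v)\,dh\cdot\prod_p\Orb_v(\phi_p).$$
By (\ref{realorb}), Proposition~\ref{weight}, and Lemma~\ref{minimal}, this
vanishes unless $v$ is locally soluble and has the minimal invariants of
some $E\in F$. In that case it equals $k(H(v)/T^{24})/\#E(\Q)[4]$.

As in the proof of Proposition~\ref{tail}, the curves with a rational point
of order $2$ contribute $O(T^{12+\epsilon})$. For every other curve,
Proposition~\ref{param} gives $\#S_4(E)-\#S_2(E)$ irreducible orbits. After
rescaling the height, we obtain
\begin{equation}\label{dyadic}
\sum_{E\in F}\bigl(\#S_4(E)-\#S_2(E)\bigr)k(H(E)/X)
=c_k'X^{5/6}+O\bigl(X^{(20-\eta)/24+\epsilon}\bigr).
\end{equation}

Choose a smooth $k_0\ge0$, supported in $[1/2,2]$, with
$\sum_{j\in\Z}k_0(2^jt)=1$. For $t>0$, we have
\begin{align*}
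\one_{t<1}&=k_0(t)\one_{t<1}+\sum_{j\ge1}k_0(2^jt),\\
\max\{1-t,0\}&=k_0(t)\max\{1-t,0\}+\sum_{j\ge1}\bigl(k_0(2^jt)-2^{-j}\cdot(2^jt)k_0(2^jt)\bigr).
\end{align*}
Only finitely many functions $k$ occur here, at the scales $X/2^j$. So
(\ref{dyadic}) holds for $k=\one_{t<1}$ with any $\eta<32/17$, and for
$k=\max\{1-t,0\}$ with any $\eta<2$. The resulting exponents are
$\frac34+\frac1{204}+\epsilon$ and $\frac34+\epsilon$.

The number $N(F;X)$ of curves in $F$ of height less than $X$ is a constant
times $X^{5/6}$, up to $O(X^{1/2})$. By \cite[Theorem 1 and \S2]{ST}, the
sum of $\#S_2(E)$ over these curves is $3N(F;X)+O(X^{3/4})$. Integrating in
$X$ gives the corresponding statements for the weight $1-H(E)/X$. Hence
each of the two sums in Theorem~\ref{cong} equals a constant times
$X^{5/6}$, up to the asserted error. By \cite[Theorem 2]{BS}, both sums are
$o(X^{5/6})$, so both constants vanish. This proves Theorem~\ref{cong}, and
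with it Theorems \ref{sharp} and \ref{cesaro}. $\Box$

\end{document}
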